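\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\title[Entropy rigidity without hyperbolicity]{Entropy rigidity for arbitrary metrics on surfaces and for Reeb flows in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that if the geodesic flow of a closed Riemannian surface has positive topological entropy and the Liouville measure is a measure of maximal entropy, then the curvature is constant and negative. Nothing is assumed about curvature or conjugate points. This follows from a classification of the Reeb flows in dimension $3$ that have a Birkhoff section and whose volume has maximal, positive entropy. Such a flow is locally homogeneous outside finitely many connections between hyperbolic closed orbits. Connections cannot occur on Seifert fibered or atoroidal manifolds. They do occur in general, as we show by a real-analytic example that is not Anosov.
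\end{abstract}
\maketitle

\section{Introduction}

The entropy of an invariant volume is at most the topological entropy, and equality is expected to be a sign of algebraic structure. Katok \cite{K2} proved that on a surface of genus at least two without focal points, equality for the Liouville measure forces constant curvature. By \cite{FrM}, his proof only needs the absence of conjugate points. Foulon \cite{Fo} proved the corresponding theorem for contact Anosov flows in dimension $3$. His conjecture for volume-preserving Anosov flows is treated in \cite{DSLVY,Go}, and a proof of Katok's conjecture for negatively curved manifolds of higher dimension is given in the recent preprint \cite{OAI}. All of these results start from hyperbolicity or from the absence of conjugate points.

Erchenko, Vinhage and Yang \cite{EVY} constructed normal forms for a flow around a hyperbolic closed orbit and applied them to the rigidity of contact Anosov flows. Their normal form needs only that one orbit to be hyperbolic. In this paper we use it to remove the global hypothesis from entropy rigidity. All objects below are $C^\infty$, and all closed manifolds are connected.

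\begin{introthm}\label{A}
Let $g$ be a Riemannian metric on a closed surface whose geodesic flow has positive topological entropy. Then the Liouville measure is a measure of maximal entropy if and only if $g$ has constant negative curvature.
\end{introthm}

Positivity of the entropy is automatic when the Euler characteristic is negative. On the sphere and the torus, the theorem says that the Liouville entropy is strictly smaller than the topological entropy unless both vanish.

Theorem~\ref{A} comes from a classification of Reeb flows. A \emph{connection} is an annulus that is both a branch of the weak unstable manifold of a hyperbolic closed orbit and a branch of the weak stable manifold of one. (See Section~\ref{s:prelim} for the relevant definitions.)

\begin{introthm}\label{B}
Let $\alpha$ be a contact form on a closed $3$-manifold $M$, with Reeb field $X$ and topological entropy $h>0$. Assume that the Reeb flow has a Birkhoff section or that $\alpha$ is nondegenerate. Then the following are equivalent:
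\begin{enumerate}[label=(\alph*)]
\item The contact volume is a measure of maximal entropy.
\item There is a set $\Sigma$, the closure of a finite and possibly empty union of connections, such that on $M\setminus\Sigma$ the plane field $\ker\alpha$ is spanned by smooth vector fields $e^u,e^s$, defined up to a common sign, with
\[ [X,e^u]=-he^u,\qquad [X,e^s]=he^s,\qquad [e^u,e^s]=-X. \]
\end{enumerate}
\end{introthm}

These are the structure equations of the geodesic flow in curvature $-h^2$. We do not treat degenerate forms without a Birkhoff section. It is conjectured that there are none \cite{CDHR}, and Alves and Mazzucchelli \cite{AM} proved that the geodesic flow of every closed orientable Riemannian surface has a Birkhoff section.

The set $\Sigma$ constrains the topology of $M$.

\begin{introthm}\label{C}
Assume that the equivalent conditions of Theorem~\ref{B} hold. Then either the flow is, up to finite covers, smoothly conjugate to the geodesic flow of a closed surface of curvature $-h^2$, or $M$ contains an incompressible torus and is not Seifert fibered.
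\end{introthm}

In particular, these conditions never hold on $S^3$, on $\mathbb T^3$, or on a hyperbolic manifold. Finally, the second alternative does occur, so the Anosov hypothesis cannot simply be deleted from Foulon's theorem.

\begin{introthm}\label{D}
There is a nondegenerate real-analytic contact form on a closed $3$-manifold whose Reeb flow is not Anosov, has positive entropy, and has the contact volume as its unique measure of maximal entropy.
\end{introthm}

The example is a contact version of the blow-up construction of Katok and Lewis \cite{KL}. Theorem~\ref{B} resembles the theorems of Zdunik \cite{Zd} and Cantat--Dupont \cite{CD} in complex dynamics, and our rescaling of unstable curves is modeled on the use of Zalcman's lemma in \cite{CD}. The idea of finding a positive density of times with bounded geometry is due to Burguet \cite{Bu}. We rely heavily on the work of Buzzi, Crovisier and Sarig \cite{BCS1,BCS2}.

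\subsection*{Organization of the paper and outline of proofs}
Section~\ref{s:prelim} collects the results that we quote. In Section~\ref{s:data}, maximal entropy gives vector fields $e^u,e^s$ on a dense family of unstable and stable manifolds. They are expanded and contracted at exactly the rate $h$, and $|d\alpha(e^u,e^s)|=1$ at transverse intersections. We also show that every closed orbit is hyperbolic. The main task is then to bound $e^u$ and $e^s$, which are unbounded in the example of Theorem~\ref{D}.

In Section~\ref{s:conn}, we construct $\Sigma$. The normal form lets us compute the passage of an orbit along a chain of connections. It shows that the Lyapunov exponents in a chain satisfy $\sum 1/\chi_j=1/h$, so that a whole passage expands no faster than the rate $h$. In Section~\ref{s:bounds}, we prove that $e^u$ and $e^s$ are bounded away from $\Sigma$. In Section~\ref{s:homog}, we deduce Theorem~\ref{B}. In Section~\ref{s:top}, we prove Theorems~\ref{C}, \ref{A} and~\ref{D}.

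\section{Preliminaries}\label{s:prelim}

We write $(\vp^t)$ for the Reeb flow and $m$ for the normalized contact volume. The derivative $D\vp^t$ preserves $X$ and $\ker\alpha$. We embed $M$ in a Euclidean space in order to measure higher derivatives. The notation $a\asymp b$ means that $a/b$ is bounded above and below by positive constants.

\subsection{Birkhoff sections}\label{ss:section}
A \emph{Birkhoff section} is a compact immersed surface whose boundary covers a finite union of closed orbits, called the \emph{binding}, whose interior is embedded and transverse to $X$, and which meets every orbit segment of some fixed length. Replace each binding orbit by its torus of normal rays. The flow lifts to a smooth flow on the resulting compact manifold. Since hitting times are bounded, the class dual to the section is positive on all asymptotic cycles of this flow. By \cite{Fr1}, there is a global section $S$ that is transverse to the flow up to the boundary.

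We denote its return map by $f$ and its return time by $r>0$. Both are smooth on $S$. The form $d\alpha$ induces a smooth invariant probability measure $m_S$, with positive density in the interior of $S$.

\subsection{Normal forms}
Let $\gamma$ be a hyperbolic closed orbit. If its multipliers are negative, we pass to the double cover of a tubular neighborhood in the next statement.

\begin{theorem}[{\cite[Theorem A]{EVY}}]\label{t:nf}
There are smooth coordinates $(\sigma,x,y)\in\R/\Z\times\R^2$ near $\gamma$ and smooth positive functions $a,\chi$ such that
\[ X=a(xy)\,\partial_\sigma+\chi(xy)\,(x\partial_x-y\partial_y). \]
\end{theorem}

Here $\chi(0)$ is the positive Lyapunov exponent of $\gamma$. A \emph{branch} of $\gamma$ is a component of $W^{cu}(\gamma)\setminus\gamma$ or of $W^{cs}(\gamma)\setminus\gamma$. It is an annulus that winds once around $\gamma$ if the multipliers are positive, and twice otherwise. The local branches cut a neighborhood of $\gamma$ into four or two \emph{quadrants}. Each quadrant lies between a stable and an unstable branch.

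Consider the quadrant $x,y>0$, and put $I=xy$ and $\ell=-\log I$. Fix a small $\delta>0$. The parts of $\{y=\delta\}$ and $\{x=\delta\}$ where $|I|$ is small are its \emph{entrance} and \emph{exit annuli}. Both have coordinates $(\sigma,I)$. For $I>0$, the flow carries the first to the second by
\begin{equation}\label{e:dulac}
(\sigma,I)\longmapsto(\sigma+a(I)T,\,I),\qquad\text{in time }\ T=\frac{\ell+2\log\delta}{\chi(I)} .
\end{equation}

\subsection{Homoclinic classes}
Let $f$ be a smooth diffeomorphism of a closed surface. Its hyperbolic ergodic measures, including its saddles, are partitioned into \emph{classes} by the homoclinic relation. To a class we associate the closure $HC$ of the transverse homoclinic points of any of its saddles. We use the following results of \cite[Theorem 1 and \S\S3--4]{BCS1}.
\begin{enumerate}[label=(H\arabic*)]
\item For each $c>0$, only finitely many classes contain a measure of entropy greater than $c$. The sets $HC$ of two distinct classes intersect in a set of zero topological entropy.
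\item A class contains at most one equilibrium state of a given H\"older potential. Its support is $HC$.
\item Given finitely many measures in a class, there is an irreducible countable Markov shift, with a H\"older coding map, to which they lift. The invariant measures of the shift project to the class with the same entropy, and the unstable direction is H\"older on the shift.
\item The local stable leaves of a horseshoe that are tangent to a given smooth curve form a family of transverse Hausdorff dimension zero.
\end{enumerate}
A \emph{$(\chi,\ve)$-Pesin block} is a set of points $y$ for which $\|Df^k|E^s(f^ny)\|$ and $\|Df^{-k}|E^u(f^ny)\|$ are at most $Ce^{-\chi k+\ve|n|}$, for all $k\ge0$ and $n\in\Z$, with a uniform $C$.
\begin{enumerate}[label=(H\arabic*),resume]
\item \cite[Theorem G]{BCS2} Fix a class and a H\"older potential. Suppose there is $\chi>0$ such that, for every $\ve>0$, some $(\chi,\ve)$-Pesin block has measure bounded away from zero for all ergodic measures in the class of nearly maximal pressure. Then H\"older observables satisfy exponential large deviation estimates for the equilibrium state.
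\end{enumerate}
We also use the upper semicontinuity of entropy \cite{Ne}, and Katok's closing lemma and horseshoe theorem \cite{K1}.

\subsection{Prime ends}
In this subsection, $F$ is an orientation-preserving homeomorphism of a closed oriented surface. It preserves a finite nonatomic measure that is positive on open sets, and all its periodic points are topologically conjugate to linear saddles. Branches and connections are now curves. Let $Z$ be an invariant continuum and $U$ an invariant component of its complement. Then $U$ has finitely many ends. For an end $b$, let $Z(b)\subset Z$ be the set of limits of sequences in $U$ that tend to $b$. If $Z(b)$ is not a point, $b$ has a circle of prime ends. We use the following facts.
\begin{enumerate}[label=(P\arabic*)]
\item An invariant branch that meets $Z$ is contained in $Z$ \cite{Ma,OC2}.
\item An invariant branch is a connection or accumulates on both adjacent sectors of its saddle \cite[Theorem 1.2]{OC1}.
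\item A fixed prime end is reached by an arc $\beta\subset U$ that tends to a fixed saddle. In linearizing coordinates, for every small $\rho$, some component of $U\cap\partial[-\rho,\rho]^2$ meets both $\beta$ and its own image, and these components tend to the prime end \cite[Lemmas 2.2, 2.3 and Theorem 2.4]{OC1}.
\item If $U$ is a disc with irrational prime ends rotation number, then either $\partial U$ has no periodic points, or the surface is a sphere and the complement of $U$ contains exactly one periodic point \cite[Theorem A]{KLN}.
\end{enumerate}
The next lemma is a variant of Mather's theorem \cite{Ma}.

\begin{lemma}\label{l:polygon}
If $Z(b)$ contains a periodic point $q$ and some other point, then it is a finite union of saddles and connections.
\end{lemma}

\begin{proof}
We replace $F$ by a power whenever needed to fix ends, saddles and branches. We first show that the rotation number at $b$ is rational. After a measure-preserving modification on a compact subset of $U$, the map preserves a curve around each end. Cut along these curves, discard the compact part of $U$, attach discs, and extend the map so that it preserves measure. The end $b$ now belongs to an invariant disc with boundary $Z(b)$. If the rotation number were irrational, the second case of (P4) would hold. The fixed points in the disc would have total index $1$, so $q$ would have index $1$ by the Lefschetz formula. But $q$ has index $-1$.

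So we may assume that there is a fixed prime end, and we return to the original surface. Let $q'$ and $\beta$ be as in (P3), with $F(x,y)=(\lambda x,y/\lambda)$ near $q'$. We claim that $U$ contains the germ of a sector of $q'$ that tends to $b$. Suppose that $\beta$ or the components in (P3) meet a branch of $q'$ arbitrarily close to $q'$. By (P1) this branch lies in $U$, and by invariance so do the adjacent sectors. Otherwise $\beta$ and these components all lie in one sector, say $x,y>0$. A component that meets its image contains the corner of the square between $(\rho/\lambda,\rho)$ and $(\rho,\rho/\lambda)$. These corners fill a fundamental domain of the sector, which proves the claim.

Now consider a branch adjacent to a sector contained in $U$. If it misses $Z$, then the sector on its other side is contained in $U$. Otherwise it lies in $Z$ by (P1), so it is a connection by (P2). In that case the sector at its other endpoint, on the same side, is contained in $U$. There are finitely many fixed points, so this process closes up. The sectors obtained, together with strips along the connections, form a neighborhood of the end $b$.
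\end{proof}

\section{Periodic data from maximal entropy}\label{s:data}

From now until Section~\ref{s:top}, we assume that $m$ has entropy $h=h_{\mathrm{top}}>0$ and that the flow has a Birkhoff section. Put $\tau=hr$. By Abramov's formula, every $f$-invariant probability measure satisfies
\begin{equation}\label{e:pressure}
h_\nu(f)\le\int\tau\,d\nu,
\end{equation}
with equality for $m_S$. To apply (H1)--(H5), we extend $f$ to a closed surface and extend $\tau$ to a positive function. Invariant measures concentrated near $\partial S$ have small entropy, by upper semicontinuity. We can therefore take $\tau$ so large outside $S$ that \eqref{e:pressure} is strict for ergodic measures outside $S$. Then $m_S$ is an equilibrium state for $-\tau$, and the pressure is zero.

\begin{lemma}\label{l:components}
The measure $m_S$ has finitely many ergodic components $m_1,\dots,m_k$. They lie in distinct classes, and they are all the ergodic equilibrium states for $-\tau$. Every ergodic measure $\nu$ in one of these classes has positive Lyapunov exponent $\int\tau\,d\nu$.
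\end{lemma}

\begin{proof}
An ergodic equilibrium state has entropy at least $\min\tau$, so it is hyperbolic. By (H1) and (H2), there are finitely many, and they lie in distinct classes. The sets $HC$ of $m_1,\dots,m_k$ cover $S$. By (H1), every ergodic equilibrium state thus lies in the class of some $m_i$, and it equals $m_i$ by (H2).

Lift $\nu$ and $m_i$ to a shift as in (H3). The lift of $m_i$ is an equilibrium state of zero pressure for $-\tau$. It is also one for $-\log\|Df|E^u\|$, by Ruelle's inequality and Pesin's formula. On an irreducible Markov shift, the equilibrium state of a H\"older potential of zero pressure has a continuous Jacobian whose logarithm is cohomologous to minus the potential \cite{BS}. Hence the two potentials are cohomologous, and they have the same integral against the lift of $\nu$.
\end{proof}

For each $i$, choose a horseshoe $\Lambda_i$ in the class of $m_i$ and a periodic orbit in $\Lambda_i$ that is accumulated by $\Lambda_i$ along all four branches. Let $p_i$ be the corresponding closed orbit of the flow, and put
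\[ W^u=\bigcup_iW^{cu}(p_i),\qquad W^s=\bigcup_iW^{cs}(p_i). \]
The transverse intersections of $W^u$ and $W^s$ are dense in $M$, by (H2).

The exponent of $p_i$ is $h$. Linearizing the flow on its strong stable and unstable manifolds gives smooth nonvanishing vector fields $e^u$ on $W^u$ and $e^s$ on $W^s$. They are defined up to sign, are tangent to these surfaces and to $\ker\alpha$, and satisfy
\begin{equation}\label{e:equiv}
D\vp^t e^u=e^{ht}\,e^u\circ\vp^t,\qquad D\vp^te^s=e^{-ht}\,e^s\circ\vp^t .
\end{equation}
We normalize them so that $|d\alpha(e^u,e^s)|=1$ along each $p_i$.

\begin{lemma}\label{l:area}
At every transverse intersection point of $W^u$ and $W^s$, we have $|d\alpha(e^u,e^s)|=1$.
\end{lemma}

\begin{proof}
Let $z$ be a transverse intersection point of $W^{cu}(p_i)$ and $W^{cs}(p_j)$. The measures $m_i$ and $m_j$ are absolutely continuous, so the Hopf argument gives $i=j$ \cite{HHTU}. Take a basic set that contains $p_i$ and $z$ and avoids the binding. All its closed orbits have exponent $h$, by Lemma~\ref{l:components}. By Liv\v sic's theorem, it carries a continuous unstable field $\pm\tilde e^u$ that satisfies \eqref{e:equiv} and agrees with $\pm e^u$ on $p_i$. The stable field defined by $|d\alpha(\tilde e^u,\tilde e^s)|=1$ also satisfies \eqref{e:equiv}. The ratio $|\tilde e^u|/|e^u|$ is constant along the orbit of $z$ and tends to $1$ in the past. Likewise $|\tilde e^s|/|e^s|$ is constant and tends to $1$ in the future.
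\end{proof}

\begin{lemma}\label{l:tail}
For every neighborhood $D$ of $\bigcup p_i$, there are $C,c>0$ such that
\[ m\{x:\vp^sx\notin D\text{ for }0\le s\le t\}\le Ce^{-ct}\qquad\text{for all }t\ge0. \]
\end{lemma}

\begin{proof}
We verify the hypothesis of (H5) for $-\tau$ on the class of $m_i$, following \cite[\S3]{BCS2}; see also \cite{LuY}. Let $\nu_n$ be ergodic measures in the class whose pressures tend to zero. Any limit $\mu$ is an equilibrium state, hence a convex combination of the $m_j$. By Lemma~\ref{l:components}, the positive exponent of $\nu_n$ converges to the mean positive exponent of $\mu$. The negative exponents are the opposites of the positive ones. So the lifts of $\nu_n$ to the projective tangent bundle along $E^u$ and $E^s$ converge to those of $\mu$.

Put $\chi=\frac13\min\tau$ and fix a small $\eta>0$. Let $Y$ be the set where $\|Df^N|E^s\|$ and $\|Df^{-N}|E^u\|$ are both less than $e^{-2\chi N}$. Choose $N$ so that $m_j(Y)>1-\eta/10$ for all $j$. The two conditions are open in the projective bundle, so $\nu(Y)>1-\eta/4$ for every ergodic $\nu$ in the class with pressure close to zero. By the maximal ergodic inequality, the following holds for $y$ in a set of $\nu$-measure at least $1/2$: for every $n$, at most $\eta(2n+1)$ of the points $f^jy$, $|j|\le n$, lie outside $Y$. Cut orbit segments into blocks of length $N$ in the most favorable of the $N$ possible ways. This gives
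\[ \|Df^{-k}|E^u(f^ny)\|\le C_Ne^{-2\chi k+C\eta(|n|+k)}, \]
with $C$ independent of $\eta$, and the same bound for $E^s$. If $C\eta\le\min(\chi,\ve)$, these points lie in a fixed $(\chi,\ve)$-Pesin block.

Now apply (H5) to a smooth nonnegative function supported in $D\cap S$ and positive on $p_i\cap S$. Its mean is positive by (H2). Since $r$ is bounded, the estimate for $f$ gives the one for the flow.
\end{proof}

\begin{corollary}\label{c:hyp}
Every closed orbit is hyperbolic.
\end{corollary}

\begin{proof}
Otherwise both multipliers of some closed orbit have modulus one. For every $\ve>0$ and large $t$, the tube of radius $e^{-\ve t}$ around it stays close to it for time $t$. This contradicts Lemma~\ref{l:tail}.
\end{proof}

\section{Chains of connections}\label{s:conn}

In this section we construct $\Sigma$ and describe the flow near it.

\begin{definition}
An unstable branch is \emph{null} if it has no transverse intersection with $W^s$. A stable branch is \emph{null} if it has no transverse intersection with $W^u$. We let $\Sigma$ be the union of the null branches and of their closed orbits.
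\end{definition}

The orbits $p_i$ have no null branches.

\begin{lemma}\label{l:conn}
Every null branch is a connection.
\end{lemma}

\begin{proof}
By symmetry, consider an unstable branch. A component $L$ of its trace on $S$ is an unstable branch of a saddle $q$ of $f$, possibly on $\partial S$. Pass to a power of $f$ that preserves $L$, and let $Z$ be the closure of $L$.

We claim that $Z$ contains no point $p\in p_i\cap S$. Take a small rectangle around $p$ that misses $q$, with sides in $W^s$ and $W^u$. A smaller neighborhood of $p$ is separated from each stable side by a family of stable leaves of $\Lambda_i$ of positive transverse dimension. The curve $L$ is disjoint from $W^u$. If it entered the smaller neighborhood, it would have to cross all the leaves of one of these families. By (H4) it would cross one of them transversally, and hence it would cross $W^s$ transversally. This proves the claim.

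Thus $Z$ misses $W^s$, so it is nowhere dense. Double $S$ along its boundary. By Corollary~\ref{c:hyp}, all periodic points of the doubled map are topological saddles. Each component of the complement of $Z$ is periodic and meets $W^s$ or its mirror image. So it contains a point of $\bigcup p_i\cap S$ or of its mirror image, and there are finitely many components. After passing to a further power, a given point $z\in L$ belongs to $Z(b)$ for a fixed end $b$ of an invariant component. By invariance $q\in Z(b)$. Lemma~\ref{l:polygon} shows that $z$ lies on a connection, which must be $L$.
\end{proof}

A null unstable branch is disjoint from $W^u$, so it is also null as a stable branch, and conversely. The form $\alpha$ is closed on a connection. Hence the two ends of a connection, oriented by the flow, are homotopic in it and have the same length. By Corollary~\ref{c:hyp}, there are finitely many closed orbits of bounded period. It follows that only finitely many closed orbits can be reached from a given one along connections.

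If the unstable branch of a quadrant is null, the \emph{next} quadrant is the one at the other end of this connection, on the same side. A \emph{chain} is a sequence $Q_1,\dots,Q_n$ of quadrants, each next after the previous one, such that the stable branch of $Q_1$ and the unstable branch of $Q_n$ are not null. These two are its \emph{entrance} and \emph{exit branches}. We allow $n=1$.

The flow from the exit annulus of a quadrant to the entrance annulus of the next one is a smooth map $(\sigma,I)\mapsto(\psi(\sigma,I),I\,u(\sigma,I))$, where $u>0$ and $\psi$ has degree one in $\sigma$. The transit time is smooth. We compose these maps with \eqref{e:dulac} and use the coordinates $(\sigma,\ell)$, with $\sigma\in\R$. The passage map $G=(G_1,G_2)$ through successive quadrants with exponents $\chi_1,\dots,\chi_n$, and its transit time $T$, then satisfy
\begin{equation}\label{e:G}
G_1=\sigma+b\ell+O(1),\qquad G_2=\ell+O(1),\qquad T=\ell\sum_j\frac1{\chi_j}+O(1),
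\end{equation}
for some $b>0$. Moreover, \emph{all derivatives of positive order of $G$ and $T$ with respect to $(\sigma,\ell)$ are bounded}. We call the corresponding orbit segments \emph{passages}, and $I=e^{-\ell}$ their \emph{level}.

\begin{lemma}\label{l:nocycle}
Every quadrant belongs to a chain.
\end{lemma}

\begin{proof}
Otherwise there is a cyclic sequence of quadrants, each next after the previous one. One turn around it at level $e^{-\ell}$ takes time $\asymp\ell$ and changes $\ell$ by $O(1)$. So for large $\ell$, a set of volume $\asymp e^{-\ell}$ stays near the cycle for time at least $c\ell^2$. The cycle is disjoint from the $p_i$, so this contradicts Lemma~\ref{l:tail}.
\end{proof}

\begin{proposition}\label{p:chain}
The exponents in every chain satisfy
\begin{equation}\label{e:sum}
\sum_{j=1}^n\frac1{\chi_j}=\frac1h .
\end{equation}
Moreover, $|dI(e^u)|$ is bounded on the set of points where $W^u$ meets the circle $\{I=0\}$ of the entrance annulus.
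\end{proposition}

\begin{proof}
By \eqref{e:G}, we can choose $\ell_N\to\infty$ and integers $k_N$ such that $G_1(\sigma,\ell_N+\ell)-k_N$ converges, locally in $C^\infty$, to a function $g(\sigma,\ell)$. For each $\sigma_0$, the function $g(\sigma_0,\cdot)$ maps onto $\R$. By Sard's theorem, its critical values have Hausdorff dimension zero.

The exit branch is not null. By the inclination lemma, it crosses transversally a family of stable leaves of some $\Lambda_i$ of positive dimension, and leaves in $W^s$ are dense in this family. So there is $\ell_0$ with $\partial_\ell g(\sigma_0,\ell_0)\ne0$ such that an arc $\beta\subset W^s$ in the exit annulus crosses $\{I=0\}$ transversally at $g(\sigma_0,\ell_0)$. The same arc works for nearby $\sigma_0$. By compactness, finitely many arcs work for all $\sigma_0\in[0,1]$, with $\ell_0$ bounded and $|\partial_\ell g|$ bounded away from zero.

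Suppose that $W^u$ crosses the entrance circle transversally at $z=(\sigma_0,0)$. Such points exist because the entrance branch is not null. The trace of $W^u$ near $z$ is a graph $\sigma=\sigma_0+O(e^{-\ell})$, and the same estimate holds for its derivative in $\ell$. For large $N$, its image under $G$ therefore crosses $\beta$ transversally, at a point coming from $\ell=\ell_N+O(1)$. Since $d\ell=-e^{\ell}dI$, the vector $D\vp^Te^u$ equals, modulo $X$,
\[ -e^\ell\, dI(e^u)\,(\partial_\ell G_1)\,\partial_\sigma+O(|e^u|). \]
By Lemma~\ref{l:area} and \eqref{e:equiv}, for large $N$,
\[ e^{hT}=|d\alpha(D\vp^Te^u,e^s)|\asymp e^\ell\,|dI(e^u(z))|, \]
with constants independent of $z$. Letting $N\to\infty$ and comparing with \eqref{e:G} gives \eqref{e:sum}. Then $e^{hT}\asymp e^\ell$, so $|dI(e^u(z))|\asymp1$. At a nontransverse intersection point, $dI(e^u)=0$.
\end{proof}

\begin{proposition}\label{p:finite}
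The set $\Sigma$ is the closure of finitely many connections, and each of its components has nonzero $H_2(\,\cdot\,;\Z/2)$. The closed orbits outside $\Sigma$ have exponent $h$.
\end{proposition}

\begin{proof}
Suppose a closed orbit has a stable branch and an unstable branch that are not null. The quadrant between them is a chain, so the exponent is $h$ by \eqref{e:sum}. Then \eqref{e:sum} forces every quadrant of this orbit to be a chain by itself, so the orbit has no null branches. This proves the last assertion. It also shows that a closed orbit in $\Sigma$ has all its stable branches null or all its unstable branches null.

Consider the finite complex of closed orbits and connections in $\Sigma$ that can be reached from a given orbit. At least two ends of connections are attached to each orbit with positive multipliers. At an orbit with negative multipliers, connections are attached with degree two. Follow connections in both directions until the path closes up or ends at orbits with negative multipliers. This gives a nonzero $2$-cycle modulo $2$.

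Let $Z$ be a union of $N$ such complexes. Each component of $M\setminus Z$ is open and invariant, so there are at most $k$ components. By duality,
\[ N\le\dim H_2(Z;\Z/2)\le k+\dim H_2(M;\Z/2).\qedhere \]
\end{proof}

The entrance and exit branches of chains are disjoint from $\Sigma$. A point close to $\Sigma$ lies in $\Sigma$, on one of these branches, or on a passage of small level. Fix a small open neighborhood $V$ of $\Sigma$ whose closure misses the $p_i$ and the first entrance annulus and last exit annulus of every chain in $\Sigma$. Put
\[ K=M\setminus V . \]
Every orbit outside $\Sigma$ meets the interior of $K$. We extend $I$ as a first integral to a neighborhood of any given compact piece of an entrance branch.

\begin{lemma}\label{l:pass}
For each $t_0\ge0$, there are constants $c,C_j>0$ with the following property. Suppose that $x,\vp^tx\in K$ and $\vp^sx\in V$ for $0<s<t-t_0$. Then
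\begin{equation}\label{e:Dj}
\|D^j\vp^t\|\le C_je^{jht}\quad\text{on }B(x,ce^{-ht}),\qquad j\ge1.
\end{equation}
If $t$ is large, then $x$ is close to a fixed compact piece of an entrance branch, $|I(x)|\asymp e^{-ht}$, and
\begin{equation}\label{e:Dv}
|D\vp^tv|\le C\big(e^{ht}|dI(v)|+|v|\big),\qquad v\in T_xM.
\end{equation}
\end{lemma}

\begin{proof}
Only large $t$ matters. The part of the segment in $V$ then belongs to a single passage of small level $I$. Such a passage lies in $V$ except for a bounded time at each end. So $x$ and $\vp^tx$ are within bounded time of its two ends. By \eqref{e:G} and \eqref{e:sum}, $I\asymp e^{-ht}$. On a ball of radius $cI$, the function $\ell$ varies by $O(1)$ and its $j$-th derivative is $O(I^{-j})$. The estimates follow because $G$ and $T$ have bounded derivatives in $(\sigma,\ell)$.
\end{proof}

\section{Uniform bounds away from the connections}\label{s:bounds}

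In this section we prove that $e^u$ is bounded on $W^u\cap K$, together with all its derivatives along unstable curves.

\begin{lemma}\label{l:exp}
There is $C$ such that $\|D\vp^t(x)\|\le Ce^{5ht/4}$ whenever $t\ge0$ and $x,\vp^tx\in K$.
\end{lemma}

\begin{proof}
Every ergodic measure that is not carried by $\Sigma$ has top exponent at most $h$. Indeed, if it is hyperbolic, then its exponent is a limit of exponents of closed orbits outside $\Sigma$, and Proposition~\ref{p:finite} applies. Let $\phi(x,v)=\frac{d}{dt}\big|_{t=0}\log|D\vp^tv|$ on the projectivization of $\ker\alpha$. It follows that $\int(\phi-h)\,d\nu\le0$ for every finite invariant measure $\nu$ on this bundle that gives no mass to the fibers over $\Sigma$.

If the lemma fails, there are orbit segments in this bundle, from $K$ to $K$ and of lengths $t_n\to\infty$, on which the average of $\phi-h$ is at least $h/4$. For an integer $L$, delete the maximal time intervals spent in $V$ that are longer than $L$. There are at most $t_n/L$ of them. By Lemma~\ref{l:pass} with $t_0=0$, the integral of $\phi-h$ over each is at most $\log C_1$.

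Divide the time measure on what remains by $t_n$, and pass to a limit $\nu_L$ along a subsequence common to all $L$. The measure $\nu_L$ is supported over the compact set $\vp^{[0,L]}K$, which misses $\Sigma$. It is invariant up to an error $O(1/L)$, and $\int(\phi-h)\,d\nu_L\ge h/4-(\log C_1)/L$. As $L\to\infty$, the measures $\nu_L$ increase to an invariant measure that contradicts the first paragraph.
\end{proof}

Choose $t_0\ge1$ so large that $e^{-ht_0/6}\le\frac12$ and $Ce^{5ht/4}\le\frac12e^{4ht/3}$ for $t\ge t_0$. For $x\in W^u\cap K$, let $t$ be the least time $t\ge t_0$ with $\vp^{-t}x\in K$, and call $x_1=\vp^{-t}x$ the \emph{predecessor} of $x$. Lemma~\ref{l:pass} applies to the segment from $x_1$ to $x$. We may assume that $C_1\ge2$. After decreasing $c$, we also have
\begin{equation}\label{e:D1}
\|D\vp^t\|\le e^{4ht/3}\quad\text{on }B(x_1,ce^{-ht}).
\end{equation}

Let $x=x_0,x_1,x_2,\dots$ be the successive predecessors. Let $t_j$ be the time from $x_j$ to $x_{j-1}$, and put $s_j=t_1+\dots+t_j$. Define
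\[ F(x)=|e^u(x)|,\qquad H(x)=A\sup_{j\ge1}e^{-hs_{j-1}/4}F(x_j), \]
where $A\ge C_1$ is a large constant chosen in the next lemma. The supremum is finite because $x_j$ tends to some $p_i$. By \eqref{e:equiv} and \eqref{e:Dj},
\begin{equation}\label{e:rec}
F(x)\le C_1F(x_1),\qquad H(x)=\max\big\{e^{-ht_1/4}H(x_1),\,AF(x_1)\big\}\ge F(x).
\end{equation}
Let $\xi_x\colon\R\to W^u$ be the integral curve of $e^u$ with $\xi_x(0)=x$.

\begin{lemma}\label{l:tame}
If $A$ is large and $\kappa>0$ is small, there are constants $B_2=1,B_3,B_4,\dots$ such that
\[ |\xi_x^{(j)}(a)|\le B_jH(x)^j\qquad\text{for }x\in W^u\cap K,\ \ |a|\le\kappa/H(x),\ \ j\ge2 . \]
\end{lemma}

\begin{proof}
Fix $n$. Say that $x$ is \emph{$H$-tame} if $F(x)\le H$ and $|\xi_x^{(j)}|\le B_jH^j$ on $[-\kappa/H,\kappa/H]$ for $2\le j\le n$. Write $y=x_1$ and $t=t_1$. We claim that if $y$ is $H$-tame, then $x$ is $H'$-tame with $H'=\max\{e^{-ht/4}H,AF(y)\}$.

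By \eqref{e:equiv}, $\xi_x(a)=\vp^t\xi_y(e^{-ht}a)$, up to the orientation of the curves. On the interval of radius $\kappa e^{-ht}/H'\le\kappa/H$, we have
\[ |\xi_y'|\le F(y)+\kappa e^{-ht}H^2/H'\le(A^{-1}+\kappa)H' . \]
So this piece of $\xi_y$ lies in $B(y,ce^{-ht})$ if $\kappa\le c$ and $A^{-1}+\kappa\le1$.

Differentiate $j$ times. By \eqref{e:D1}, the term containing $\xi_y^{(j)}$ is at most $e^{(4/3-j)ht}B_jH^j\le\frac12B_j(H')^j$. By \eqref{e:Dj}, every other term is at most a constant times a product of factors $e^{-(i-1)ht}|\xi_y^{(i)}|$, where the indices $i<j$ add up to $j$. Such a factor is at most $(A^{-1}+\kappa)H'$ if $i=1$, and at most $B_i(H')^i$ if $i\ge2$. For $j=2$, these terms contribute at most $\frac12(H')^2$ if $A^{-1}+\kappa$ is small. For $j\ge3$, they contribute at most $\frac12B_j(H')^j$ if $B_j$ is large in terms of $B_2,\dots,B_{j-1}$. This proves the claim, with constants independent of $n$.

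All points in a compact neighborhood of $p_i$ in $W^{cu}(p_i)$ are $H_*$-tame for some $H_*$. Iterating the claim from $x_J$ shows that $x$ is $\max\{H(x),e^{-hs_J/4}H_*\}$-tame for large $J$. Let $J\to\infty$.
\end{proof}

The next lemma says that a long passage makes $e^u$ shorter.

\begin{lemma}\label{l:loss}
If $\kappa$ is small, then $F(x)\le C\big(1+e^{-ht_1/2}H(x_1)\big)$ for all $x\in W^u\cap K$.
\end{lemma}

\begin{proof}
Put $t=t_1$ and $H=H(x_1)$. For bounded $t$, use \eqref{e:rec}. For large $t$, the function $w=I\circ\xi_{x_1}$ is defined on $[-\kappa/H,\kappa/H]$ and satisfies $|w(0)|\asymp e^{-ht}$ and $|w''|\le CH^2$. Suppose $|w'(0)|\ge C'e^{-ht/2}H$, where $C'$ is a large constant. Then $w$ has a zero within distance $2|w(0)/w'(0)|$ of the origin, and at this zero $|w'|\ge|w'(0)|/2$. There the curve meets a fixed compact piece of the entrance branch, so $w'$ is bounded by Proposition~\ref{p:chain}. In either case,
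\[ |dI(e^u(x_1))|=|w'(0)|\le C(1+e^{-ht/2}H). \]
Now apply \eqref{e:Dv} to $e^u(x)=e^{-ht}D\vp^te^u(x_1)$.
\end{proof}

\begin{proposition}\label{p:bounded}
The function $F$, and hence $H$, is bounded on $W^u\cap K$.
\end{proposition}

\begin{proof}
Suppose not. Replace a point where $F$ is large by the point that maximizes $F$ among it and its predecessors. We obtain, for arbitrarily large $R$, a point $x$ with $F(x)=R$ and $F(x_j)\le R$ for all $j$. Write $F_j=F(x_j)$ and $H_j=H(x_j)$, so that $F_j\le H_j\le AR$. Put $J=\lfloor\log R/(2\log C_1)\rfloor$. Then $F_j\ge\sqrt R$ for $j\le J$. All constants below are independent of $R$.

\emph{Step 1: the mean of the $t_j$ is bounded.} For large $R$ and $1\le j\le J$, Lemma~\ref{l:loss} gives $F_{j-1}\le Ce^{-ht_j/2}H_j$. We use this bound if $H_{j-1}=AF_j$. Otherwise $H_{j-1}=e^{-ht_j/4}H_j$, and we use $F_{j-1}\le C_1F_j$. In both cases
\[ H_{j-1}F_{j-1}\le Ce^{-ht_j/4}H_jF_j . \]
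Since $H_0F_0\ge R^2$ and $H_JF_J\le AR^2$, it follows that $s_J\le CJ$.

\emph{Step 2: many curves have bounded geometry.} If $H_{j-1}\ne AF_j$, then $H_{j-1}\le e^{-ht_0/4}H_j$. In every case $H_{j-1}\le AH_j$. Since $H_0\ge H_J/A$, a definite proportion of the indices $j\le J$ satisfy $H_{j-1}=AF_j$, that is, $e^{-ht_j/4}H_j\le AF_j$. By Step 1, $t_j$ is bounded for at least half of these. Thus a definite proportion of the indices $j\le J$ are \emph{good}, meaning that $H_j\le CF_j$.

For a good index, Lemma~\ref{l:tame} shows that the curve $a\mapsto\xi_{x_j}(a/F_j)$ has unit speed at $0$ and bounded second derivative on a fixed interval. For $l>j$, the definition of $H$ gives $F_l\le Ce^{h(s_l-s_j)/4}F_j$. Hence the unit vector $v=e^u(x_j)/F_j$ satisfies
\begin{equation}\label{e:back}
|D\vp^{-t}v|\le Ce^{-3ht/4}
\end{equation}
for $t=s_l-s_j$. Every backward visit to $K$ occurs within time $t_0$ of one of these times, so \eqref{e:back} holds whenever $\vp^{-t}x_j\in K$.

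\emph{Step 3: passing to the limit.} Let $R\to\infty$ along a sequence. Let $\mathcal N$ be the set of accumulation points, in the projectivization of $\ker\alpha$, of the lines $\R e^u(x_j)$ with $j$ good. Let $\nu$ be a limit of the time averages along the orbit of $\R e^u$ from $x_J$ to $x_0$. This is an invariant probability measure. By Steps 1 and 2, it gives positive mass to the union of the images of $\mathcal N$ under the flow for times in $[0,1]$. So $\mathcal N$ contains a line $\R v\subset T_zM$, where $z\in K$ is typical for the projection of $\nu$.

The orbit of $z$ is recurrent and avoids $\Sigma$, so it visits the interior of $K$ at arbitrarily negative times. At those times \eqref{e:back} passes to the limit. Therefore $z$ has nonzero exponents in $\ker\alpha$, and $v$ spans its unstable direction.

By Katok's closing lemma, the local weak stable manifold of $z$ is a $C^1$ limit of local weak stable manifolds of closed orbits passing near $z$. These orbits lie outside $\Sigma$, so their unstable branches cross $W^s$ transversally. By the inclination lemma, the local weak stable manifold of $z$ is a $C^1$ limit of pieces of $W^s$.

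A subsequence of the rescaled curves from Step 2 converges in $C^1$ to a curve through $z$ tangent to $v$. This curve crosses a fixed compact piece of $W^s$ transversally near $z$. Hence the approximating curves cross that piece at an angle bounded below, at points where $|e^u|\ge F_j/2\ge\sqrt R/2$. At these points $|d\alpha(e^u,e^s)|\to\infty$, which contradicts Lemma~\ref{l:area}.
\end{proof}

Reversing time gives the same bounds for $e^s$ and its integral curves.

\section{The homogeneous structure}\label{s:homog}

The neighborhood $V$ was arbitrarily small. So near any point outside $\Sigma$, the integral curves of $e^u$ and $e^s$ have uniformly bounded derivatives of all orders, on an interval of uniform length.

\begin{lemma}\label{l:cont}
The fields $\pm e^u$ and $\pm e^s$ extend continuously to $M\setminus\Sigma$, where they satisfy \eqref{e:equiv} and $|d\alpha(e^u,e^s)|=1$. Through every point they have smooth integral curves, with locally uniform bounds on all derivatives.
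\end{lemma}

\begin{proof}
Approximate $z\notin\Sigma$ by transverse intersection points of $W^u$ and $W^s$, and pass to a limit of the integral curves through them. We obtain smooth curves $\xi,\zeta$ through $z$, tangent to $\ker\alpha$, with $|d\alpha(\xi'(0),\zeta'(0))|=1$.

Let $\tilde\xi$ be any limit of integral curves of $e^u$ with $\tilde\xi(0)=z$ and $\tilde\xi'(0)\ne0$. It is tangent to $\xi$ at $z$. Otherwise two traces of $W^u$ on a local section would cross transversally, which is impossible. So $\tilde\xi$ is transverse to $\zeta$. The approximating traces of $W^u$ and $W^s$ then cross near $z$, and Lemma~\ref{l:area} gives $|d\alpha(\tilde\xi'(0),\zeta'(0))|=1$. Hence $\tilde\xi'(0)=\pm\xi'(0)$. The same argument applies to $e^s$. Uniqueness of these limits gives the continuous extensions, and the limit curves are integral curves.
\end{proof}

\begin{proof}[The proof of Theorem \ref{B}]
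Assume (b). The set $\Sigma$ has zero volume. By recurrence and the first two bracket relations, the positive exponent of $m$ is $h$ almost everywhere. Pesin's formula gives (a).

Assume (a). Almost every ergodic component of $m$ has positive entropy, so it is hyperbolic. By Katok's closing lemma, $m$ is a limit of convex combinations of measures on closed orbits. If $\alpha$ is nondegenerate, the flow then has a Birkhoff section by \cite[Theorem 1.1]{CDHR}. Thus Sections~\ref{s:data}--\ref{s:bounds} and Lemma~\ref{l:cont} apply in both cases.

Almost every point returns to a compact subset of $M\setminus\Sigma$ in backward time, and so does every point of its strong unstable manifold. By \eqref{e:equiv}, that manifold is tangent to $e^u$. The conditional measure of $m$ on it has a density $\rho$ with respect to arc length given by \cite{LY}
\[ \frac{\rho(y)}{\rho(x)}=\lim_{t\to\infty}\frac{\|D\vp^{-t}|E^u(y)\|}{\|D\vp^{-t}|E^u(x)\|}=\frac{|e^u(x)|}{|e^u(y)|}. \]
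For the last equality we use \eqref{e:equiv} and the continuity of $|e^u|$, along the return times. So the conditional meas is invariant under translation along $e^u$. In other words, $e^u$ is divergence free in the sense of distributions. The same holds for $e^s$.

Locally, choose signs with $d\alpha(e^u,e^s)=1$. The coframe dual to $(X,e^u,e^s)$ consists of $\alpha$, $\theta^u=-\iota_{e^s}d\alpha$ and $\theta^s=\iota_{e^u}d\alpha$. We have $\iota_{e^u}(\alpha\wedge d\alpha)=-\alpha\wedge\theta^s$ and $d\alpha\wedge\theta^s=0$. So the vanishing of the divergence of $e^u$ says that $\alpha\wedge d\theta^s=0$. Likewise $\alpha\wedge d\theta^u=0$. By \eqref{e:equiv}, $\iota_Xd\theta^u=h\theta^u$ and $\iota_Xd\theta^s=-h\theta^s$. Therefore, as distributions,
\[ d\alpha=\theta^u\wedge\theta^s,\qquad d\theta^u=h\,\alpha\wedge\theta^u,\qquad d\theta^s=-h\,\alpha\wedge\theta^s . \]

These are the Maurer--Cartan equations of $SL(2,\R)$. By the Frobenius theorem for continuous forms \cite{HW}, there are local $C^1$ diffeomorphisms $\Psi$ from $SL(2,\R)$ to $M\setminus\Sigma$ that carry a left-invariant frame $E_0,E_1,E_2$ to $X,e^u,e^s$. In particular $e^u$ and $e^s$ are uniquely integrable, so their integral curves are those of Lemma~\ref{l:cont}. Hence $E_i^n\Psi$ is locally bounded for all $i$ and $n$. The operator $E_0^{2n}+E_1^{2n}+E_2^{2n}$ is elliptic for every $n$, so $\Psi$ is smooth. This proves (b).
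\end{proof}

\section{Topological obstructions and examples}\label{s:top}

\subsection{The pieces are pseudo-Anosov}
We keep the notation and assumptions of Sections~\ref{s:data}--\ref{s:homog}.

\begin{lemma}\label{l:pA}
Assume that $\Sigma\ne\emptyset$, and let $U$ be a component of $\operatorname{int}S\setminus\Sigma$. The first return map $g$ of $f$ to $U$ is conjugate to a pseudo-Anosov homeomorphism of a punctured surface, whose singularities all lie at the punctures. One-prongs are allowed. The prongs at a puncture are the traces of entrance and exit branches of chains.
\end{lemma}

\begin{proof}
The planes $\R X\oplus\R e^u$ and $\R X\oplus\R e^s$ are tangent to foliations, which trace two transverse foliations on $U$. The sets $W^u$ and $W^s$ are dense unions of leaves. An unstable branch outside $\Sigma$ is contained in $W^u$ or disjoint from it, so it is contained in a leaf. The same holds for stable branches.

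An end of $U$ approaches $\Sigma$ or a binding orbit. In both cases it is a cyclic union of regions, glued along entrance and exit branches, each of which is a trace of the passages through one chain. Consider such a chain. On the universal cover of the half $\{I>0\}$ of its entrance annulus, define two functions near $I=0$. Let $\mathsf a$ be the coordinate $\sigma$ of the point where the unstable trace meets the entrance circle. Let $\mathsf b$ be the coordinate $\sigma$ of the point where the stable trace of the image under $G$ meets the exit circle. By \eqref{e:G}, $\mathsf b-\mathsf a=b\ell+O(1)$. By transversality, $\mathsf b$ is strictly monotone along unstable traces. So $(u,s)=(2^{-\mathsf b},2^{\mathsf a})$ are coordinates in which the foliations are horizontal and vertical, and the levels $I\to0$ correspond to $us\to0$.

The entrance circle has positive intersection number $d$ with $S$, since it is homotopic to a closed orbit of the blown-up flow. Sliding along orbits identifies our region with a neighborhood of the corner in $\{u,s>0\}$, and it identifies $f^d$ with the deck transformation $(u,s)\mapsto(2u,s/2)$. The two axes correspond to the exit and entrance branches. Adding a point at each end therefore gives a closed surface on which the foliations have standard singularities with at least one prong. The Poincar\'e--Hopf formula gives $\chi(U)<0$.

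Measure unstable segments by $|\theta^u|$ and stable segments by $|\theta^s|$. The map $f$ expands the former and contracts the latter by a factor of at least $e^{h\min r}$. Segments of small diameter have bounded length, also near the punctures. Indeed, an unstable segment with $2^{-n-1}\le u\le2^{-n}$ is carried by $f^{dn}$ to a segment of bounded length near the exit annulus, so the lengths of such segments are summable in $n$. The stable case is symmetric.

Take a characteristic finite cover of $U$ that is ramified at every puncture, fill in the punctures, and lift $g$. All singularities now have at least two prongs. We claim that the lift is expansive. Suppose that two orbits stay close and lie on different local stable leaves. One of the two points is the endpoint of an unstable segment that crosses only local stable leaves separating them. All forward images of this segment have the same property, so they have small diameter and bounded length. This is impossible. By symmetry the two points also share a local unstable leaf, so they are equal.

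By Hiraide \cite{Hi} and Lewowicz \cite{Le}, the lift is conjugate to a pseudo-Anosov map. Its transverse measures are unique up to scale, so they descend to $U$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{C}]
Let $\Sigma$ be the set constructed in Section~\ref{s:conn}. Suppose it is empty. Then $M$ or a double cover has a global frame satisfying the relations of Theorem~\ref{B}. So this manifold is the quotient of the universal cover of $SL(2,\R)$ by a cocompact lattice, and the flow is induced by the diagonal subgroup. This is the first alternative.

Suppose that $\Sigma\ne\emptyset$, and let $N$ be a regular neighborhood of it. It consists of solid tori around the closed orbits, joined by thickened annuli along curves that wind once or twice. So $N$ is Seifert fibered. By Proposition~\ref{p:finite}, no component of $N$ is a solid torus. Hence $\partial N$ consists of tori that are incompressible in $N$.

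Let $P$ be a component of $M\setminus\operatorname{int}N$. By Lemma~\ref{l:pA}, it is obtained from the mapping torus of a pseudo-Anosov map by filling in the binding orbits that lie in $P$. Each of these is a hyperbolic orbit, so its meridian crosses exactly two unstable prongs. Fill the tori of $\partial P$ along slopes that cross at least three unstable prongs. There are infinitely many such slopes on each torus. By Fried's surgery \cite{Fr2}, the resulting closed manifold $P'$ carries a pseudo-Anosov flow, in which the new cores are singular closed orbits. We use two facts about such flows. Their closed orbits have infinite order in the fundamental group \cite{GO,FM}. If there is a singular orbit, the manifold is not Seifert fibered \cite{Br,BF}.

If a torus of $\partial P$ were compressible in $P$, we could fill it along a slope different from the compressing one. Its core would then have finite order in $\pi_1(P')$. So $\partial N$ is incompressible on both sides, and hence in $M$.

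If $M$ were Seifert fibered, then so would be $P$, which is obtained by cutting $M$ along incompressible tori. Filling along slopes different from the fibers would make $P'$ Seifert fibered, a contradiction.
\end{proof}

\subsection{Geodesic flows}

\begin{proof}[The proof of Theorem \ref{A}]
In constant negative curvature, the Liouville measure has maximal entropy. For the converse, pass to the orientation cover, which changes neither entropy. The geodesic flow is a Reeb flow on a circle bundle, and it has a Birkhoff section by \cite[Theorem D]{AM}. By Theorem~\ref{C}, it is Anosov. So the surface has negative Euler characteristic $\chi$ and no conjugate points \cite{Kl}.

We finish with Katok's argument. The unstable bundle is the graph of a continuous solution $u$ of the Riccati equation $Xu+u^2+\mathsf K=0$, where $\mathsf K$ is the curvature. By Pesin's formula and the Gauss--Bonnet theorem,
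\[ h_m=\int u\,dm\le\Big(\int u^2\,dm\Big)^{1/2}=\Big(\frac{-2\pi\chi}{\operatorname{Area}(g)}\Big)^{1/2}\le h_{\mathrm{top}} . \]
The last inequality holds for every metric on the surface \cite{K2}. Equality forces $u$ to be constant, and then $\mathsf K=-u^2$ is constant and negative.
\end{proof}

\subsection{An example with connections}

\begin{proof}[The proof of Theorem \ref{D}]
Take the geodesic flow of a closed oriented surface of curvature $-1$, and two distinct closed orbits with the same period $T$, for instance a closed geodesic and its reverse. Near each of them the contact form is linear in the sense of \cite[\S5]{EVY}: in suitable analytic coordinates,
\[ \alpha=T(1+xy)\,d\sigma+\tfrac12(x\,dy-y\,dx). \]
Put $x=\sqrt{2\rho}\cos\phi$ and $y=\sqrt{2\rho}\sin\phi$. Then
\[ \alpha=T(1+\rho\sin2\phi)\,d\sigma+\rho\,d\phi,\qquad \alpha\wedge d\alpha=T\,d\sigma\wedge d\rho\wedge d\phi . \]
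This formula defines an analytic contact form on $\mathbb T^2\times\{|\rho|<\ve\}$, which is invariant under $(\rho,\phi)\mapsto(-\rho,-\phi)$. Remove the two orbits. Identify a punctured neighborhood of the first with $\{\rho>0\}$, and one of the second with $\{\rho<0\}$ by means of this symmetry. We obtain a closed analytic contact manifold, whose Reeb field near the new torus is
\[ T^{-1}\partial_\sigma+2\rho\cos2\phi\,\partial_\rho-\sin2\phi\,\partial_\phi . \]

The torus $\{\rho=0\}$ is invariant. It consists of four hyperbolic closed orbits of exponent $2$ and four connections, so the flow is not Anosov. (Here \eqref{e:sum} reads $\frac12+\frac12=1$.) Outside this torus, the flow and its volume are those of the geodesic flow with two orbits removed. Hence all closed orbits are hyperbolic, the topological entropy is $1$, and the contact volume is the unique measure of maximal entropy.
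\end{proof}

\end{document}
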